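# The polynomial-time threshold for streaming non-monotone submodular maximization is 4/9

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximization of a non-negative submodular function under a cardinality constraint $k$, in one pass over an adversarially ordered stream. Alaluf, Ene, Feldman, Nguyen and Suh turn any offline $\alpha$-approximation into a streaming $(\frac{\alpha}{1+\alpha}-\varepsilon)$-approximation. With the best current offline algorithm, this gives $0.317$ in polynomial time. We give a polynomial-time $(4/9-\varepsilon)$-approximation that stores $k\,\varepsilon^{-O(1)}$ elements. We also prove that $4/9$ is optimal: any larger constant requires $\Omega(n/k)$ memory or $e^{\Omega(k)}$ queries. With the same memory and update bounds as the original algorithm, we obtain $2/5-\varepsilon$.

## 1. Introduction

Let $f:2^V\to\mathbb R_{\ge0}$ be submodular and not necessarily monotone, and let $\mathrm{OPT}=\max_{|S|\le k}f(S)$. The $n\ge k$ elements of $V$ arrive one at a time, in an arbitrary order fixed in advance. An algorithm may query $f$ on any set, feasible or not, consisting of stored elements and the arriving element. Approximation ratios are in expectation. As usual, a number occupies one word and arithmetic has unit cost.

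### Previous results

Alaluf et al. [1] obtain the ratio $\frac{\alpha}{1+\alpha}-\varepsilon$ from any offline $\alpha$-approximation. They store $O(k/\varepsilon^2)$ elements and make $O(\varepsilon^{-2}\log k)$ queries per arrival. In exponential time this gives $1/2-\varepsilon$, which is optimal [1, 10].

To our knowledge, this reduction still gives the best polynomial-time ratio, and later gains have come only from better offline algorithms. The offline ratio has risen from $0.385$ to $0.401$ (Buchbinder and Feldman [5]), to $4/9$ (Aggarwal [2]), and to $2\sqrt3-3\approx0.464$ (Aggarwal and Du [3]). The last gives $(3-\sqrt3)/4\approx0.317$ in a stream. Since $\alpha\le0.478$ for polynomially many queries [14], the guarantee $\alpha/(1+\alpha)$ can never exceed $0.324$.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1/2]$ there is a randomized single-pass $(4/9-\varepsilon)$-approximation algorithm that stores $k\,\varepsilon^{-O(1)}$ elements and numbers. It makes $\varepsilon^{-O(1)}\log (2n)$ queries per arrival, and its total running time is polynomial in $n$ and $1/\varepsilon$.

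**Theorem 2.** For every $\varepsilon\in(0,1/2]$ there is $c_\varepsilon>0$ such that the following holds for all sufficiently large $k$ and all $n\ge2k$. No randomized single-pass algorithm with memory at most $c_\varepsilon n/k$ and at most $e^{c_\varepsilon k}$ queries is a $(4/9+\varepsilon)$-approximation on all streams of length at most $n$. Memory may be counted in elements or in bits, as defined in Section 6.

Taking $n$ to be a large power of $k$ shows that **$4/9$ is the exact threshold for polynomial time and $\mathrm{poly}(k,\log n)$ memory**. The two restrictions together are strictly more severe than either alone, since polynomial time alone allows $0.464$ and small memory alone allows $1/2-\varepsilon$.

The exponent of $1/\varepsilon$ in Theorem 1 is large, and we have not optimized it. The next theorem keeps the memory and update bounds of [1].

**Theorem 3.** There is a polynomial-time single-pass $(2/5-\varepsilon)$-approximation algorithm that stores $O(k/\varepsilon^2)$ elements and makes $O(\varepsilon^{-2}\log(2k))$ queries per arrival. Only its post-processing is randomized.

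| Polynomial time, one pass | Ratio (up to $\varepsilon$) | Memory |
|---|---|---|
| [1], as published | $0.2779$ | $O(k/\varepsilon^2)$ |
| [1] combined with [3] | $0.317$ | $O(k/\varepsilon^2)$ |
| Theorem 3 | $0.4$ | $O(k/\varepsilon^2)$ |
| Theorem 1 (optimal by Theorem 2) | $4/9\approx0.444$ | $k\,\varepsilon^{-O(1)}$ |

Theorem 1 cannot extend to matroids. There, no single-pass semi-streaming algorithm beats $0.31857$, even for monotone functions [11].

### Approach and credit

Split an optimal set into its stored part $O_1$ and its discarded part $O_2$, and let $b=|O_2|$. Suppose that, for some $\lambda$, we have a random set $X$ of about $b$ stored elements such that

- each element lies in $X$ with small probability,
- $\mathbb E f(X)\gtrsim\lambda b$, and
- discarded elements have expected marginal value at most about $\lambda$ on $X$.

Then $g(Y)=\mathbb Ef(X\cup Y)$ satisfies $g(\emptyset)+g(O_1)\gtrsim\mathrm{OPT}$. Offline, we can spend the remaining budget to obtain $\frac49(g(\emptyset)+g(O_1))$.

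Threshold greedy [4] guarantees the second property if it fills its budget and the third if it does not. Our main contribution is a data structure that provides both at once, for every $b$ (Section 5).

Sparse sampling and the use of disjoint solutions come from [1]. The offline coefficient $4/9$, and the method of proving it by an ordered-coordinate first-order inequality valid for all comparators, are due to Aggarwal [2]. We need the additional term $g(\emptyset)$, so we give a full proof, based on the double greedy hybrid argument [7]. The lower bound couples a version of the coverage functions of Feldman, Norouzi-Fard, Svensson and Zenklusen [10] with the hidden bipartition of Feige, Mirrokni and Vondrák [9].

## 2. Preliminaries

Write $f(A\mid B)=f(A\cup B)-f(B)$, $t^+=\max(t,0)$ and $t^-=\max(-t,0)$. For $x\in[0,1]^V$, let $|x|=\sum_ex_e$, and let $R(x)$ contain each $e$ independently with probability $x_e$. The multilinear extension is $F(x)=\mathbb Ef(R(x))$. We write $x\vee Y$ for the coordinatewise maximum of $x$ and $\mathbf 1_Y$. We use the following standard facts.

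- **(F1)** The partial derivatives of $F$ are nonincreasing, and $F$ is concave along non-negative directions [8]. In particular, $F(\gamma x)\ge\gamma F(x)$ for $\gamma\in[0,1]$.
- **(F2)** If $|x|\le k$, randomized pipage rounding finds in polynomial time a feasible subset of the support of $x$ with expected value at least $F(x)$ [8]. With (F1), this gives $F(x)\le\max(1,|x|/k)\,\mathrm{OPT}$ for every $x$.
- **(F3)** If a random set $X$ contains each element with probability at most $q$, then $\mathbb Ef(X\cup Y)\ge(1-q)f(Y)$ for every fixed $Y$ [6, Lemma 2.2].
- **(F4)** If $S_1,\dots,S_q$ are disjoint, then $\sum_cf(S_c\mid Y)^-\le f(Y)$. To see this, add to $Y$ all the $S_c$ with negative marginal value, and use submodularity and non-negativity.

Throughout, $O$ is a fixed optimal set and $U$ is the set of elements stored at the end of the stream. Put $O_1=O\cap U$, $O_2=O\setminus U$ and $b=|O_2|$. For $x$ supported on $U$, submodularity gives

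$$F(x\vee O_1)\ge F(x\vee O)-\sum_{e\in O_2}\mathbb Ef(e\mid R(x)).\tag{1}$$

We also need a rough running estimate of the optimum. The following lemma combines ideas from [12, 13].

**Lemma 4.** With $O(k)$ memory and $O(\log(2k))$ queries per arrival, one can deterministically maintain a nondecreasing number $v$ with $v\le\mathrm{OPT}_t\le8v$, where $\mathrm{OPT}_t$ is the optimum of the current prefix. Moreover, $v\ge f(\{e\})$ for every arrived $e$.

*Proof.* Start with $v=f(\emptyset)$. For each power of two $\lambda>v/k$, keep two disjoint sets $A_1,A_2$, initially empty. When $e$ arrives:

1. Raise $v$ to at least $f(\{e\})$.
2. For each $\lambda$, add $e$ to the set on which its marginal value is larger, provided that this value is at least $\lambda$.
3. Raise $v$ to at least the value of every set kept, and drop all $\lambda\le v/k$.

Between arrivals, $\lambda|A_i|\le f(A_i)\le v<k\lambda$. So the sets remain feasible after the next insertion, and $v\le\mathrm{OPT}_t$. Sets with $\lambda>v$ are empty and need not be represented. The other sizes sum to $O(k)$.

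If $v=0$, then $\mathrm{OPT}_t=0$. Otherwise take $\lambda\in(v/k,2v/k]$, and let $O'$ be optimal for the prefix. An element of $O'\cap A_2$ has marginal value on $A_1$ at most its gain when it entered $A_2$. An element in neither set has marginal value below $\lambda$. Hence
$$f(O'\cup A_1)\le f(A_1)+f(A_2)+k\lambda\le4v,$$
and likewise for $A_2$. Finally, $f(O')\le f(O'\cup A_1)+f(O'\cup A_2)\le 8v$. ∎

While $v=0$, our algorithms discard arriving elements. We assume $\mathrm{OPT}>0$.

## 3. Completing a fractional solution

Let $g$ be a non-negative submodular function on a set of $u$ elements, with multilinear extension $G$. Given $p\in[0,1]^u$, number the coordinates so that $p_1\le\dots\le p_u$. Define

$$c_i=\begin{cases}p_i(1-p_i)&p_i\le1/2,\\ 1/4&p_i>1/2,\end{cases}\qquad y_i=\frac{p_i+c_i}{2+c_i}.$$

Since $c_i\le p_i$, we have $y_i\le p_i$. Recall that $\partial_iG$ does not depend on coordinate $i$, and put

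$$A_i=\partial_iG(y_{<i},\mathbf 0_{>i}),\qquad B_i=-\partial_iG(y_{<i},\mathbf 1_{>i}),\qquad\Gamma_i=(1-y_i)A_i-y_iB_i.$$

This defines vectors $y=y(p)$ and $\Gamma=\Gamma(p)$.

**Lemma 5.** For every set $Q$,
$$g(Q)+g(\emptyset)\le\tfrac94G(y)+\langle\Gamma,\mathbf 1_Q-p\rangle.$$

*Proof.* Let $q=\mathbf 1_Q$. By (F1), $-B_i\le\partial_iG(y_{<i},q_{>i})\le A_i$. In particular, $A_i+B_i\ge0$. Changing $q$ into $y$ one coordinate at a time gives

$$\begin{aligned}g(Q)-G(y)&=\sum_i(q_i-y_i)\,\partial_iG(y_{<i},q_{>i})\\&\le\sum_i\big[q_i(1-y_i)A_i+(1-q_i)y_iB_i\big]\\&=\langle\Gamma,q-p\rangle+\sum_i\big[p_i(1-y_i)A_i+(1-p_i)y_iB_i\big].\end{aligned}$$

The last bracket is at most $y_iA_i+c_i(1-y_i)B_i$, because the difference equals
$$\frac{c_i-p_i(1-p_i)}{2+c_i}\,(A_i+B_i)\ge0.$$

Telescoping gives $\sum_iy_iA_i=G(y)-g(\emptyset)$. It also gives, for every $s$,
$$\sum_{i\ge s}(1-y_i)B_i=G(y)-G(y_{<s},\mathbf 1_{\ge s})\le G(y).$$
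Multiply this by $c_s-c_{s-1}\ge0$, where $c_0=0$, and sum over $s$. The result is $\sum_ic_i(1-y_i)B_i\le G(y)/4$. Combining these bounds proves the lemma. ∎

**Lemma 6 (completion).** Given $x\in[0,1]^U$, an integer $a\ge0$, a number $\tau\ge\mathrm{OPT}$ and $\eta>0$, one can compute a random feasible set $S\subseteq U$ such that, for every $Q\subseteq U$ with $|Q|\le a$,

$$\mathbb Ef(S)\ge\frac49\big(F(x)+F(x\vee Q)\big)-\frac{(|x|+a-k)^+}{k}\,\tau-\eta\tau.$$

The time is $\mathrm{poly}(|U|,1/\eta)$ and the space is $O(|U|)$.

*Proof.* Assume $u=|U|\ge1$. The function $g(Y)=F(x\vee Y)$ on $U$ is non-negative and submodular. All values of $f$ on subsets of $U$ lie in $[0,H]$, where $H=u\tau$. So $O(u)$ queries give an unbiased estimate $\widehat\Gamma$ of $\Gamma(p)$ with coordinates in $[-H,H]$.

Run $T$ steps of projected gradient ascent [15] on $\{p\in[0,1]^U:|p|\le a\}$, with directions $\widehat\Gamma$ and step size $\rho=1/(H\sqrt T)$. Projection does not increase the distance to $\mathbf 1_Q$, so

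$$2\rho\langle\widehat\Gamma^s,\mathbf 1_Q-p^s\rangle\le\|p^s-\mathbf 1_Q\|_2^2-\|p^{s+1}-\mathbf 1_Q\|_2^2+\rho^2uH^2.$$

Summing over $s$ shows that a uniformly random iterate $p$ has $\mathbb E\langle\Gamma(p),\mathbf 1_Q-p\rangle\le uH/\sqrt T$. Take $T=\lceil u^4/\eta^2\rceil$. By Lemma 5, the vector $y=y(p)$ satisfies $|y|\le a$ and
$$\mathbb EG(y)\ge\tfrac49\big(g(\emptyset)+g(Q)\big)-\eta\tau.$$

Now $G(y)=F(x')$, where $x'_e=x_e+y_e-x_ey_e$ and so $|x'|\le|x|+a$. Let $\gamma=k/\max(k,|x'|)$. By (F1) and (F2),
$$F(x')-F(\gamma x')\le(1/\gamma-1)F(\gamma x')\le\frac{(|x'|-k)^+}{k}\,\tau.$$
Round $\gamma x'$ using (F2). ∎

To *complete* $x$ means to apply Lemma 6 for all $a\in\{0,\dots,k\}$ and keep the best set. The analysis always uses $Q=O_1$ and $a=|O_1|\le k-b$.

## 4. Proof of Theorem 3

The streaming phase is essentially that of [1]. Let $q=\lceil1/\varepsilon\rceil$, and maintain $v$ by Lemma 4, updating it first at each arrival. For every power $\lambda$ of $1+\varepsilon$ with $\lambda\ge v/(20k)$, keep $2q$ disjoint sets. For each $\lambda$, add the arriving element $e$ to one set $S$ with $|S|<k$ and $f(e\mid S)\ge\lambda$, if there is one.

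Sets with $\lambda>v$ are empty and are not represented. Every set has size at most $8v/\lambda$. Summing over $\lambda$ gives the stated memory and query bounds.

The post-processing tries every possible value of $b$. It completes all the vectors described below, with $\tau=8v$ and $\eta=\varepsilon$, and returns the best feasible set it encounters.

If $b=0$, completing $x=0$ suffices. Suppose $b\ge1$. Call a threshold *short* if at least $q$ of its sets have fewer than $b$ elements. All thresholds above $v$ are short. Let $\lambda$ be the smallest short threshold that is at least $v/(20k)$, and let $S_1,\dots,S_q$ be such sets for it. They are not full, so $f(e\mid S_c)<\lambda$ for all $e\in O_2$ and all $c$.

**Case 1: $\lambda$ is the smallest threshold kept.** Then $\lambda b\le\mathrm{OPT}/10$. By (1) and (F3), the average of $f(S_c\cup O_1)$ over $c$ is at least $(9/10-\varepsilon)\mathrm{OPT}$. Completing the vectors $\mathbf 1_{S_c}$ gives $(2/5-O(\varepsilon))\mathrm{OPT}$.

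**Case 2: $\lambda/(1+\varepsilon)$ is kept and is not short.** Take the first $b$ elements of $q$ of its sets. This gives disjoint sets $H_1,\dots,H_q$ of size $b$, each of value at least $\beta:=\lambda b/(1+\varepsilon)$. If $\beta\ge\frac25\mathrm{OPT}$, then $H_1$ suffices. Otherwise put $s_c=|S_c|/b$ and
$$x^{c,d}=\big((1-s_c)\mathbf 1_{H_d}\big)\vee S_c,\qquad\text{so that }|x^{c,d}|\le b.$$
By concavity,
$$F(x^{c,d})\ge s_cf(S_c)+(1-s_c)f(S_c\cup H_d)\ge(s_c^2+1-s_c)\beta-f(S_c\mid H_d)^-.$$
Choose $c$ and $d$ uniformly. Since $s^2+1-s\ge3/4$, (F4) gives $\mathbb EF(x^{c,d})\ge\frac34\beta-\varepsilon\,\mathrm{OPT}$. By (1) and (F3),
$$\mathbb EF(x^{c,d}\vee O_1)\ge(1-2\varepsilon)\mathrm{OPT}-(1+\varepsilon)\beta.$$
Completion therefore yields
$$\tfrac49(\mathrm{OPT}-\beta/4)-O(\varepsilon)\mathrm{OPT}\ge(\tfrac25-O(\varepsilon))\mathrm{OPT}.$$
Rescaling $\varepsilon$ proves the theorem. ∎

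## 5. Proof of Theorem 1

The loss $\beta/4$ in Section 4 arises because nearby thresholds can produce unrelated sets of very different sizes. A random choice between two such sets can have the right expected size, value and marginals, but its size is not concentrated.

We therefore maintain a ladder of distributions over sets, with closely spaced mean sizes. Each level runs threshold greedy. When its mean size has grown slightly, we restore it by mixing the level with the one below, and we mix the two thresholds in the same proportion. Only nearby sizes are mixed, so the variance stays small. Each distribution is represented by a fixed number of sets, which we call particles.

**Proposition 7.** Let $L$ be an integer larger than a suitable absolute constant, and suppose that $\tau\ge\mathrm{OPT}$ is given in advance. There is a single-pass algorithm whose output has expected value at least $\frac49\mathrm{OPT}-O(\tau/L)$. It uses $kL^{O(1)}$ memory, $L^{O(1)}\log(2n)$ queries per arrival, and $\mathrm{poly}(n,L)$ time.

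All constants in $O(\cdot)$ and $\Omega(\cdot)$ in this section are absolute.

### 5.1 Weights and scores

Set
$$K=L^4,\quad r=L^5,\quad\kappa=L^{-6},\quad\xi=L^{-7},\quad N=L^{55},\quad m=kL^{12},\quad\delta=\frac1{2L^{16}},\quad\Lambda=\frac{L\tau}k.$$
Note that $\delta m=k/(2K)$.

For a set $S$, let $R_S=R(\delta\mathbf 1_S)$ and $h(S)=\mathbb Ef(R_S)$. Let $S_{<e}$ be the set of elements of $S$ that arrived before $e$. Define the *weight*
$$w(e\mid S)=\mathbb E\min\{1,\;f(e\mid R_S)^+/\Lambda\}\quad\text{for }e\notin S,$$
with $w(e\mid S)=0$ for $e\in S$. Define the *score*
$$\sigma(S)=\frac1m\sum_{e\in S}w(e\mid S_{<e}).$$

**Lemma 8.** Let $S\subseteq S'$.

- (a) $h(S')\ge(1-\delta)h(S)$, and $w(e\mid S')\le w(e\mid S)$ for all $e$.
- (b) If $e\notin S'$, then $\delta\Lambda\,\big(w(e\mid S)-w(e\mid S')\big)\le h(e\mid S)-h(e\mid S')$.
- (c) $h(S)\ge(1-\delta)\,\delta m\Lambda\,\sigma(S)$.

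*Proof.* Couple the samples so that $R_S=R_{S'}\cap S$. The first claim is (F3), conditioned on $R_S$. For $e\notin S'$ we have $f(e\mid R_S)\ge f(e\mid R_{S'})$ and $h(e\mid S)=\delta\,\mathbb Ef(e\mid R_S)$, and similarly for $S'$. The map $t\mapsto\min(1,t^+)$ is nondecreasing and 1-Lipschitz. This gives the rest of (a), and (b).

For (c), let $d_e=f(e\mid R_S\cap S_{<e})$ for $e\in S$. This variable is independent of the event $e\in R_S$. Telescoping $f(R_S)$ therefore gives
$$h(S)\ge\delta\sum_e\mathbb Ed_e^+-\delta\sum_e\mathbb Ed_e^-.$$
By submodularity and (F4),
$$\sum_{e\in S\setminus R_S}d_e^-\le\sum_{e\in S\setminus R_S}f(e\mid R_S)^-\le f(R_S).$$
Taking expectations gives $(1-\delta)\sum_e\mathbb Ed_e^-\le h(S)$. Hence $h(S)/(1-\delta)\ge\delta\sum_e\mathbb Ed_e^+\ge\delta m\Lambda\,\sigma(S)$. ∎

### 5.2 The algorithm

The algorithm keeps disjoint sets $B_1,\dots,B_{L^2}$, initially empty, which handle marginal values above $\Lambda$. It also keeps levels $j=0,\dots,K$. Level $j$ consists of:

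- $N$ *particles* $(S_j^i,z_j^i)$, each a set with a *length*, initially $(\emptyset,2j)$;
- a number $\mu_j\in[0,1]$, initially $\mu_0=1$ and $\mu_j=0$ for $j\ge1$;
- a counter $\pi_j\in[0,1]$, initially $0$.

Level $0$ never changes. A bar denotes an average over the particles of a level. For example, $\bar w_j(e)=\frac1N\sum_iw(e\mid S_j^i)$.

When the $t$-th element $e$ arrives, do the following.

1. If $f(e\mid B_c)\ge\Lambda$ for some $c$, add $e$ to one such $B_c$.
2. For each $j\ge1$, estimate $\bar w_j(e)$ by the mean of $\lceil\xi^{-2}\ln(4KLt^2)\rceil$ independent samples. If the estimate is at least $\mu_j+j\kappa$, level $j$ *accepts* $e$: add $e$ to every $S_j^i$, and add $1/m$ to every $z_j^i$ and to $\pi_j$.
3. For $j=1,\dots,K$ in this order, if $\pi_j=1$, *refresh* level $j$:
   - Let $\theta=1/(3-\pi_{j-1})\in[1/3,1/2]$.
   - Independently for each $i$, with probability $\theta$, overwrite $(S_j^i,z_j^i)$ by a copy of $(S_{j-1}^i,z_{j-1}^i)$.
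   - Set $\mu_j\leftarrow(1-\theta)\mu_j+\theta\mu_{j-1}$ and $\pi_j\leftarrow0$.
   - If some index $i$ has now gone through $r$ consecutive refreshes of level $j$ without being overwritten, *abort*.

An aborted execution outputs $\emptyset$. Otherwise, at the end of the stream, complete every vector $(\delta\mathbf 1_{S_j^i})\vee B_c$ with $\eta=1/L$, and return the best set found.

Call $\ell_j=2j+\pi_j$ the *nominal length* of level $j$. The choice of $\theta$ ensures that, just before a refresh,
$$(1-\theta)\ell_j+\theta\ell_{j-1}=2j,\tag{2}$$
and $2j$ is the nominal length just after it.

**Resources.** While $B_c$ is feasible, $\Lambda|B_c|\le f(B_c)\le\tau$. By induction on insertions, $|B_c|\le k/L$ always holds.

By the abort rule, a particle has received at most $rm$ elements since its initialization or last overwrite. Induction on $j$ gives
$$|S_j^i|/m\le z_j^i\le(r+2)j\le2L^9.\tag{3}$$
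So the memory is $O(KNmL^9)=O(kL^{80})$ on every execution. The query and time bounds are immediate from the description and Lemma 6. By (3) and (F2),
$$h(S)\le L^5\tau\quad\text{for every subset }S\text{ of a particle}.\tag{4}$$

### 5.3 The number of refreshes

The next bound does not depend on $n$ or $k$. This is why $N=L^{O(1)}$ particles suffice.

**Lemma 9.** As long as the algorithm has not aborted and all estimates have had error at most $\xi$, the total number of refreshes is at most $L^{21K}$.

*Proof.* Fix $j\ge1$. Consider a sequence of consecutive refreshes of level $j$ with no refresh of level $j-1$ between them. During this period $\mu_{j-1}$ is constant, and level $j-1$ changes only by accepting elements, at most $m$ in total. We show that the sequence has fewer than $L^{20}$ terms.

Cut the sequence into $W$ *windows* of $r+1$ refreshes each, with consecutive windows sharing an endpoint and fewer than $r$ refreshes left over. Fix a window. Let $P^i\subseteq Q^i$ be the values of $S_{j-1}^i$ at its first and last refresh. After the first $r$ refreshes of the window, every particle of level $j$ has been overwritten. From then until the last refresh,
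$$S_j^i\supseteq P^i\ \text{ for all }i,\qquad\mu_j\ge\mu_{j-1}-(2/3)^r.$$

Level $j$ accepts $m$ elements between the last two refreshes of the window. Let $D$ consist of those that level $j-1$ does not accept. Then $D$ is disjoint from every $Q^i$. For $e\in D$, the acceptance rule and Lemma 8(a) give

$$\frac1N\sum_iw(e\mid P^i\cup D_{<e})\ge\mu_j+j\kappa-\xi,$$
$$\frac1N\sum_iw(e\mid Q^i\cup D_{<e})\le\mu_{j-1}+(j-1)\kappa+\xi.$$

For $j=1$, the second inequality holds because $\mu_0=1$. The first average exceeds the second by at least $\kappa-2\xi-(2/3)^r\ge\kappa/2$. Sum over $e\in D$ and apply Lemma 8(b), then Lemma 8(a) and (4):

$$\begin{aligned}\frac{\delta\Lambda\kappa}2|D|&\le\frac1N\sum_i\big[h(P^i\cup D)-h(P^i)-h(Q^i\cup D)+h(Q^i)\big]\\&\le\frac1N\sum_i\big[h(Q^i)-h(P^i)\big]+\delta L^5\tau.\end{aligned}$$

All windows but at most one have $|D|\ge m/2$, and for these the left side is at least $\tau/(8L^9)$. The bracketed terms in the last line telescope over the windows. By (4),
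$$\frac{W-1}{8L^9}\le L^5+\frac W{2L^{11}}.$$
So $W=O(L^{14})$, and the sequence has at most $(W+1)r<L^{20}$ terms.

If level $j$ has $a_j$ refreshes in total, it follows that $a_j+1\le L^{20}(a_{j-1}+1)$. Since $a_0=0$, we get $\sum_ja_j\le KL^{20K}\le L^{21K}$. ∎

Consider a refresh of level $j$, and any function of a particle that is fixed before the coins are tossed. Its new average over level $j$ has conditional expectation $1-\theta$ times its old average over level $j$, plus $\theta$ times its average over level $j-1$. Call the refresh *typical* if:

- the new averages of $\sigma(S)$, $z$ and $(z-2j)^2$ are each within $\xi$ of their conditional expectations; and
- the absolute deviations of the new values $\bar w_j(e)$ from their conditional expectations, summed over $e\in O$, total at most $\xi k$.

Call an execution *good* if it does not abort, all estimates have error at most $\xi$, and all refreshes are typical.

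**Lemma 10.** The execution is good with probability at least $1-2/L$.

*Proof.* By Hoeffding's inequality, an estimate at time $t$ has error above $\xi$ with probability at most $1/(2KLt^2)$. The sum over all levels and times is below $1/L$.

Condition on the history before a refresh. By (3), the three scalar functions take values in $[0,4L^{18}]$. By Hoeffding's inequality, each average deviates by more than $\xi$ with probability at most
$$2\exp\big(-2N\xi^2/(16L^{36})\big)=2e^{-L^5/8}.$$
The sum of deviations over $O$ has expectation at most $k/(2\sqrt N)\le\xi k/2$, and each coin changes it by at most $k/N$. By McDiarmid's inequality, it exceeds $\xi k$ with probability at most $e^{-N\xi^2/2}$.

A given index avoids being overwritten in $r$ given consecutive refreshes of a level with probability at most $(2/3)^r$.

By Lemma 9, if the first failure is an abort or an atypical refresh, it occurs within the first $L^{21K}+1=e^{O(L^4\log L)}$ refreshes. A union bound over these refreshes, the levels and the indices bounds its probability by $e^{O(L^4\log L)-\Omega(L^5)}\le1/L$. ∎

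### 5.4 The invariants

**Lemma 11.** In a good execution, the following hold for every level $j$, after each Step 2 and after each refresh. Here $O'$ is the part of $O$ that has arrived.

$$\sum_{e\in O'}\big(\bar w_j(e)-\mu_j-j\kappa-\xi\big)^+\le3j\xi k.\tag{I1}$$

$$\bar\sigma_j\ge\mu_j\ell_j+L^2(\mu_j^2-1)-2j/L^2.\tag{I2}$$

$$|\bar z_j-\ell_j|\le3j\xi,\qquad\frac1N\sum_i(z_j^i-\ell_j)^2\le9j.\tag{I3}$$

*Proof.* The statements hold initially. They always hold for level $0$, since $\mu_0=1$ and $\ell_0=0$. Let $j\ge1$.

**Step 2.** The old terms of (I1) cannot increase, by Lemma 8(a). If the new element $e$ lies in $O$, its term is zero: either $e$ is accepted and $\bar w_j(e)$ becomes $0$, or $\bar w_j(e)\le\mu_j+j\kappa+\xi$.

An acceptance raises the right side of (I2) by $\mu_j/m$. It raises the left side by at least $(\mu_j+j\kappa-\xi)/m\ge\mu_j/m$. The differences $z_j^i-\ell_j$ do not change, so (I3) is preserved.

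**A refresh of level $j$.** Primes denote new values. By convexity of $t\mapsto t^+$ and typicality, the new left side of (I1) is at most
$$(1-\theta)\,3j\xi k+\theta\,3(j-1)\xi k+\xi k\le3j\xi k,$$
since $\theta\ge1/3$. The same calculation, together with (2), proves the first part of (I3).

For the second part, note that before the refresh $\ell_j-2j=1$ and $|\ell_{j-1}-2j|\le2$. Expand $(z-2j)^2$ around $\ell_j$ and around $\ell_{j-1}$, and use (I3) for both levels. The new average of $(z-2j)^2$ is at most
$$(1-\theta)(9j+6K\xi+1)+\theta\big(9(j-1)+12K\xi+4\big)+\xi\le9j+1-6\theta+13K\xi\le9j.$$

For (I2), let $\Delta=\mu_{j-1}-\mu_j$ and $d=\ell_j-\ell_{j-1}\in[2,3]$. By (2),

$$\begin{aligned}(1-\theta)\mu_j\ell_j+\theta\mu_{j-1}\ell_{j-1}&=\mu_j'\ell_j'-\theta(1-\theta)d\Delta,\\(1-\theta)\mu_j^2+\theta\mu_{j-1}^2&=(\mu_j')^2+\theta(1-\theta)\Delta^2.\end{aligned}$$

Typicality gives $\bar\sigma_j'\ge(1-\theta)\bar\sigma_j+\theta\bar\sigma_{j-1}-\xi$. So $\bar\sigma_j'$ exceeds the new right side of (I2) by at least
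$$\theta(1-\theta)(L^2\Delta^2-d\Delta)+\frac{2\theta}{L^2}-\xi.$$
We have $L^2\Delta^2-d\Delta\ge-9/(4L^2)$ and $1-\theta\le2/3$. Hence this quantity is at least $\theta/(2L^2)-\xi\ge0$. ∎

### 5.5 Proof of Proposition 7

Fix a good execution of the streaming phase, and let $j=\lceil bK/k\rceil$. Since $\delta m=k/(2K)$,
$$b\le\delta m\,\ell_j\le b+\frac{3k}{2K}.\tag{5}$$
Choose $i$ and $c$ uniformly and independently, and let $x=(\delta\mathbf 1_{S_j^i})\vee B_c$. Expectations below are over this choice. We use $k\Lambda/L^2=\tau/L$ throughout.

**Value of $x$.** By (I2), $\bar\sigma_j\ge\mu_j\ell_j-3L^2$. Apply (F3) to the random set $B_c$, and then use Lemma 8(c) and (5):
$$\mathbb EF(x)\ge(1-L^{-2})(1-\delta)\,\delta m\Lambda\,\bar\sigma_j\ge\Lambda\mu_jb-O(\tau/L).\tag{6}$$

**Value of $x\vee O_1$.** By (F3), $\mathbb EF(x\vee O)\ge(1-L^{-2}-\delta)\mathrm{OPT}$. Every $e\in O_2$ was refused by all the sets $B_c$. So, for $R\subseteq S_j^i$,
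$$f(e\mid B_c\cup R)\le\min\{\Lambda,f(e\mid R)^+\}.$$
The expectation of the sum in (1) is therefore at most $\Lambda\sum_{e\in O_2}\bar w_j(e)$. By (I1),
$$\sum_{e\in O_2}\bar w_j(e)\le b(\mu_j+K\kappa+\xi)+3K\xi k\le\mu_jb+O(k/L^2).$$
Hence
$$\mathbb EF(x\vee O_1)\ge\mathrm{OPT}-\Lambda\mu_jb-O(\tau/L).\tag{7}$$

**Size of $x$.** By (3), $|x|\le k/L+\delta m\,z_j^i$. By (I3) and Cauchy–Schwarz, $\mathbb E|z_j^i-\ell_j|\le3L^2$. With (5) and $|O_1|\le k-b$, this gives
$$\mathbb E\big(|x|+|O_1|-k\big)^+\le\frac kL+\frac{3k}{2K}+\frac{3L^2k}{2K}=O(k/L).\tag{8}$$

The terms $\Lambda\mu_jb$ cancel when we add (6) and (7). By Lemma 6 and (8), completing $x$ gives expected value at least $\frac49\mathrm{OPT}-O(\tau/L)$. The algorithm completes every such $x$ and returns the best result. By Lemma 10 and non-negativity, executions that are not good cost only a further $O(\tau/L)$. ∎

### 5.6 Removing the knowledge of $\tau$

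Maintain $v$ by Lemma 4, and run a copy of the algorithm for each power of two $\tau\in[8v,16Lv]$. At each arrival, first update $v$, then delete and start copies as needed, and then pass the element to the copies. There are $O(\log L)$ copies, and each has $\tau\ge\mathrm{OPT}_t$ while it runs.

At the end, use the copy with $\tau\in[8v,16v)$, so that $\tau\le16\,\mathrm{OPT}$. If this copy missed a prefix of the stream, then $v<\tau/(16L)$ at the end of that prefix. The optimum of the prefix is then below $\tau/(2L)$. By subadditivity, the suffix seen by the copy has optimum at least $\mathrm{OPT}-\tau/(2L)$.

Proposition 7, applied to this suffix, gives expected value $(4/9-O(1/L))\mathrm{OPT}$. Taking $L=\Theta(1/\varepsilon)$ proves Theorem 1. ∎

## 6. Proof of Theorem 2

We treat two notions of memory $s$.

- **Element model**, as in the lower bound of [1]. The algorithm holds at most $s$ elements between arrivals and may keep any amount of other information. It queries only held or arriving elements, and it outputs held elements.
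- **Bit model**, in the spirit of [10]. Elements have $O(\log n)$-bit names, and the algorithm keeps an arbitrary $s$-bit state between arrivals. Its queries and its output must consist of names of elements that have arrived.

Let $\gamma=\varepsilon/10$, $\ell=\lfloor\gamma^2k\rfloor$ and $n_0=\lfloor n/(2k)\rfloor$. The stream consists of groups $V_1,\dots,V_{k-\ell}$ of $n_0$ elements each, followed by a set $W$ of $2\ell$ elements. Its length is at most $n$.

Independently, choose a uniformly random element $o_i\in V_i$ for each $i$, and a uniformly random partition of $W$ into halves $W^+,W^-$. We take $c_\varepsilon\le\gamma/4$, so that $s\le\gamma n_0$.

### 6.1 A monotone function that is hard for small memory

Let $A_j=\sqrt{(k+1-j)/k}$ for $1\le j\le k+1$. For $j\le k$, let $a_j=A_j-A_{j+1}$ and $\rho_j=A_{j+1}/A_j$. Note that $\sum_ja_j=1$.

For $S\subseteq\bigcup_iV_i$, put $s_i=|(S\cap V_i)\setminus\{o_i\}|$ and

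$$u_j=\prod_{i\le\min(j,k-\ell)}\rho_i^{s_i},\qquad C(S)=1-\sum_{j=1}^ka_j\,\mathbf 1[o_j\notin S]\,u_j.$$

For $j>k-\ell$ the indicator is taken to be $1$. Each product $\mathbf 1[o_j\notin S]u_j$ has the form $\prod_{e\in S}\beta_e$ with $\beta_e\in[0,1]$. So $C$ is monotone and submodular, with values in $[0,1]$. Also $C(\emptyset)=0$, $C(\{o_i\})=a_i$, and

$$C(\{o_1,\dots,o_{k-\ell}\})=1-\sqrt{\ell/k}\ge1-\gamma.\tag{9}$$

**Lemma 12.**

- (a) On subsets of $V_1\cup\dots\cup V_i$, the function $C$ does not depend on $o_i,o_{i+1},\dots$.
- (b) If $k$ is sufficiently large and $|S|\le k$, then $C(S)\le\frac12+\gamma+\sum_{i:\,o_i\in S}a_i$.

*Proof.* (a) For such a set $S$, the terms with $j\ge i$ sum to
$$u_{i-1}\,\rho_i^{s_i}\big(A_i-a_i\mathbf 1[o_i\in S]\big)=u_{i-1}\,A_i\,\rho_i^{|S\cap V_i|},$$
where $u_0=1$. Neither this expression nor the earlier terms depend on $o_i,o_{i+1},\dots$.

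(b) By submodularity, it suffices to treat sets $S$ containing no $o_i$. We have
$$a_j=\frac1{k(A_j+A_{j+1})}\ge\frac1{2kA_j}.$$
The AM–GM inequality gives
$$1-C(S)\ge\frac12\Big(\prod_{j=1}^ku_j\Big/\prod_{j=1}^kA_j\Big)^{1/k}.$$
An element of $S\cap V_i$ contributes the factor $\rho_i^{q}$ to $\prod_ju_j$, where $q=k+1-i\ge\ell+1$. This factor equals $(1-1/q)^{q/2}\ge e^{-(1+1/\ell)/2}$. Moreover,
$$\prod_jA_j=(k!/k^k)^{1/2}\le(ek)^{1/2}e^{-k/2}.$$
Hence $1-C(S)\ge\frac12e^{-1/(2\ell)}(ek)^{-1/(2k)}$, which is at least $\frac12-\gamma$ for large $k$. ∎

### 6.2 The objective

For $T\subseteq W$, let $p=|T\cap W^+|/\ell$ and $q=|T\cap W^-|/\ell$. Define
$$\phi(p,q)=\tfrac14\Big[(p+q)^2-\big((|p-q|-\gamma)^+\big)^2\Big],$$
$$f(S\cup T)=\tfrac23\,C(S)\,\big(1-\phi(p,q)\big)+\tfrac13\big(p+q-2\phi(p,q)\big).$$

Since $pq\le\phi\le(p+q)^2/4\le(p+q)/2\le1$, we have $0\le f\le1$.

**Submodularity.** The function $\phi$ is symmetric and continuously differentiable, with
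$$\partial_p\phi=\operatorname{median}\{q-\gamma/2,\ (p+q)/2,\ q+\gamma/2\}.$$
This is non-negative and nondecreasing in both variables. So, as a function of $T$, $\phi$ has non-negative and nondecreasing marginal values $\phi(e\mid T)$.

The marginal value in $f$ of an element $e\notin W$ is $\frac23C(e\mid S)(1-\phi)$. That of an element $e\in W$ is $\frac1{3\ell}-\frac23(C(S)+1)\,\phi(e\mid T)$. Both are nonincreasing in $S$ and $T$, so $f$ is submodular.

**The optimum.** The set $\{o_1,\dots,o_{k-\ell}\}\cup W^+$ has $k$ elements. By (9) and $\phi(1,0)\le\gamma/2$,
$$\mathrm{OPT}\ge1-2\gamma.\tag{10}$$

**The symmetrized objective.** Define $f_0$ like $f$, but with $(p+q)^2/4$ in place of $\phi$. It is also non-negative and submodular, and it does not depend on the partition of $W$. It agrees with $f$ whenever $|p-q|\le\gamma$. With $x=(p+q)/2$,

$$f_0(S\cup T)=\frac49-\Big(x-\frac13\Big)^2+\frac23\Big(C(S)-\frac12\Big)(1-x^2)\le\frac49+\frac23\Big(C(S)-\frac12\Big)^+.\tag{11}$$

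### 6.3 The algorithm's value

First run the algorithm with the oracle $f_0$. We claim that it outputs each $o_i$ with probability at most $\gamma$. By Lemma 12(a), its execution up to the end of $V_i$ is independent of $o_i$.

In the element model, the algorithm therefore holds $o_i$ at the end of $V_i$ with probability at most $s/n_0\le\gamma$.

In the bit model, let the name of each element $e$ be its position together with an independent uniform tag $t_e\in\{1,\dots,n\}$. The oracle's answers do not depend on the tags. Condition on all randomness except $o_i$ and the tags of $V_i$. The state $\Sigma$ at the end of $V_i$ is then a function of these tags, and the output is a function of $(\Sigma,o_i)$.

Let $P_e$ be the probability that the output contains $e$, given $o_i=e$. Since the output must include the tag, $t_e$ can be guessed from $\Sigma$ with probability at least $P_e$. By independence of the tags and Fano's inequality,
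$$s\ge\sum_{e\in V_i}I(t_e;\Sigma)\ge\sum_{e\in V_i}(P_e\log_2n-1).$$
The average of $P_e$ is thus at most $(s/n_0+1)/\log_2n$, which is at most $\gamma$ for large $k$. This proves the claim.

By the claim, Lemma 12(b) and (11), the output of this execution has expected $f_0$-value at most $\frac49+\frac43\gamma$.

This execution is independent of the partition of $W$. For a fixed $T$, Hoeffding's inequality for sampling without replacement gives
$$\Pr[\,|p-q|>\gamma\,]\le2e^{-\gamma^2\ell/4}.$$
Take $c_\varepsilon=\gamma^4/8$. For large $k$, with probability at least $1-\gamma$, the output and all of the at most $e^{c_\varepsilon k}$ queries satisfy $|p-q|\le\gamma$. In that event, the execution with the oracle $f$ is identical and its output has the same value.

Since $f\le1$, the algorithm's expected value on the random instance $f$ is at most $\frac49+3\gamma$. The same bound therefore holds for some fixed instance. By (10), the ratio on that instance is at most
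$$\frac{4/9+3\gamma}{1-2\gamma}<\frac49+\varepsilon.\qquad∎$$
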